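\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Asymptotic cohomology of moduli spaces of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For fixed genus, we determine the asymptotic size of every Betti number of the moduli space of stable pointed curves as the number of points grows, uniformly in the degree. In each even degree, almost all of the cohomology is tautological.
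\end{abstract}
\maketitle

\section{Introduction}

The rational cohomology of the moduli space $\Mb_{g,n}$ of stable curves has a long history \cite{Keel,Manin,AC,GK,BFP,CLP}, yet its Betti numbers are known only in small genus or near the ends of the range of degrees. We solve the corresponding asymptotic problem: for fixed $g$ and large $n$, how big is $\dim H^i(\Mb_{g,n})$? The degree $i$ may vary with $n$ in any way.

The answer involves the following elementary functions of $q>0$, extended to $q=1$ by continuity:
\[
\lambda=\frac{\log q}{q-1},\qquad \tau=e^{q\lambda},\qquad \rho=\frac{\tau-1-q}{q},\qquad \kappa=-\frac{q\rho'}{\rho},\qquad \sigma=\sqrt{q\kappa'}.
\]
The function $\kappa$ increases from $0$ to $1$ (Lemma \ref{lem:parameters}). Given $n$ and $k$, put $K=k+1$, determine $q$ by $\kappa(q)=K/n$, and set
\[
\nu=\frac{n}{\tau\rho},\qquad \Lambda=q\tau\nu^{3/2},\qquad
D=\frac{K^{K+1/2}e^{-K}}{K!}\cdot\frac{n!\,\sqrt{\tau}\,\rho^{3/2-n}q^{-K}}{\sqrt{2\pi}\,\sigma n^3}.
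\]
Let $c_h$ be the sum of $1/|\Aut|$ over connected trivalent graphs with first Betti number $h$ and three labelled legs. Let $s_w$ be the dimension of the space of cusp forms of weight $w$ for $\mathrm{SL}_2(\mathbb{Z})$. Define
\[
w_h=\frac{\sqrt{2\pi}\,c_h}{2^{(3h+3)/2}\,\Gamma\left(\frac{3h+3}{2}\right)},\qquad
S(y)=2\sum_{w\geq12}\sum_{b\geq0}\frac{(w-1)s_w\,y^{w/2-6+b}}{b!\,(w-1+b)!}.
\]
Thus $w_0=1$, $w_1=\sqrt{\pi/8}$, $w_2=5/24$, and $S(0)=2/10!$.

\begin{theorem}\label{thm:main}
Fix $g\geq0$. As $n\to\infty$, uniformly for $0\leq k\leq 3n/4$,
\[
\dim H^{2k}(\Mb_{g,n})\sim D\sum_{h=0}^{g}\binom{k+g-h}{g-h}w_h\Lambda^h.
\]
If $g\geq1$, then, uniformly for $1\leq k\leq 3n/4$,
\[
\dim H^{2k+11}(\Mb_{g,n})\sim D\,\tau^2\nu\lambda^{10}S(q\lambda^2)\sum_{h=0}^{g-1}\binom{k+g-h-2}{g-h-1}w_h\Lambda^h.
\]
\end{theorem}

The restrictions lose nothing. Higher degrees follow by Poincar\'e duality, there is no odd cohomology in genus $0$, and the odd degrees up to $11$ are known exactly (Theorem \ref{thm:odd}).

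The theorem bears on three subjects, which we take in turn.

\subsection{Representation stability} Tosteson \cite{Tosteson} proved that, for fixed $g$ and $i$, the $i$th Betti number is eventually a sum $\sum_{j\leq C}f_j(n)j^n$ with each $f_j$ a polynomial. His bound $C=O(g^2i^2)$ was improved to a linear one in \cite{CKT}. Theorem \ref{thm:main} and Lemma \ref{lem:low} identify the leading term. In particular, the optimal value of $C$ is $k+1$ in the degrees $2k$ and $2k+11$ considered here.

\begin{corollary}\label{cor:low}
Fix $g$ and $\epsilon>0$. Uniformly for $k\leq(1-\epsilon)n/\log n$,
\begin{align*}
\dim H^{2k}(\Mb_{g,n})&\sim\binom{k+g}{g}\frac{(k+1)^{n+k-1}}{(k+1)!},\\
\dim H^{2k+11}(\Mb_{g,n})&\sim\binom{k+g-2}{g-1}\frac{2n^{10}}{10!}\,\frac{(k+1)^{n+k-10}}{(k+1)!}\qquad(g,k\geq1).
\end{align*}
\end{corollary}

\subsection{Tautological classes} The simplest classes on $\Mb_{g,n}$ are the fundamental classes of the closures of the strata defined by dual graphs. We call them \emph{stratum classes}. They lie in the tautological subring $RH^*$. This ring can be smaller than the even cohomology \cite{GP}, and its intersection pairing can be degenerate \cite{PT}. Both defects are asymptotically negligible.

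\begin{theorem}\label{thm:strata}
Fix $g$. Uniformly for $0\leq k\leq3n/4$, the stratum classes span a subspace of $H^{2k}(\Mb_{g,n})$ of dimension $(1-o(1))\dim H^{2k}(\Mb_{g,n})$.
\end{theorem}

\begin{corollary}
Fix $g$, and put $d=3g-3+n$. Uniformly for $0\leq k\leq d$, both $\dim RH^{2k}$ and the rank of the pairing $RH^{2k}\times RH^{2d-2k}\to\Q$ are asymptotic to $\dim H^{2k}(\Mb_{g,n})$.
\end{corollary}
\begin{proof}
The ring $RH^*$ contains an ample class, so hard Lefschetz extends the first assertion past the middle degree. The rank of the pairing is at least $\dim RH^{2k}+\dim RH^{2d-2k}-\dim H^{2k}$.
\end{proof}

\subsection{Random graphs} The $w_h$ are Wright's constants in the enumeration of connected graphs \cite{Wright}, and $h!\,w_h$ is the $h$th moment of the area $\mathcal{B}$ under a Brownian excursion \cite{Spencer}. When $k\to\infty$, the even formula therefore gives
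\[
\frac{\dim H^{2k}(\Mb_{g,n})}{\dim H^{2k}(\Mb_{0,n})}\sim\frac{\E\,(k+\Lambda\mathcal{B})^g}{g!}.
\]
If also $k=o(n)$, then $\Lambda\sim e^{-1-n/K}k^{3/2}$, so there is a transition near $k=2n/\log n$. Below it, the main contribution comes from trees, with the genus carried by vertices. Above it, the genus is carried by cycles of rational curves.

\subsection{Idea of proof} We follow the plan by which An, Drummond-Cole, and Knudsen found the asymptotic Betti numbers of graph braid groups \cite{ADK}. They show that products of elementary classes, attached to the ways of cutting a graph into the most pieces, account for the homology up to terms of slower growth. They then count those products.

Here we cut curves at nodes. In low degrees, growth comes from distributing marked points among components, and trees with the most vertices dominate. In high degrees, we forget all but three points and consider the dual graph of the stabilization, which we call the \emph{core}. Each of its edges contributes a factor of order $\sqrt{k}$, so, for a given number of cycles, cores with the most edges dominate. Coefficientwise bounds on generating functions replace the tame modules of \cite{ADK}. The final count uses a saddle point estimate that remains uniform as $k/n\to0$ (Proposition \ref{prop:saddle}).

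\subsection{Relation to previous work} For $g=0$ and fixed $k$, Corollary \ref{cor:low} is due to Aluffi--Chen--Marcolli \cite{ACM}. The closest work is that of Choi--Kiem \cite{CK0,CK}, who study the limiting distribution of the Betti numbers in fixed genus and derive formulas for individual even Betti numbers from local limit estimates. Our even formula overlaps with theirs near the middle degree, where we claim no novelty. Cotti \cite{Cotti} uses stabilization graphs to show that trivalent rational graphs govern the growth of the Euler characteristic. To our knowledge, the new results are the formula valid in all degrees, even and odd, its fixed degree case for general $g$ and $k$, and Theorem \ref{thm:strata}.

Summation over stable graphs goes back to \cite{Manin,GK}, and the reduction to trivalent cores is Wright's method \cite{Wright}. Lagrange inversion and the saddle point method are standard \cite{FS}.

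\subsection{Conventions} Cohomology is rational, and implied constants may depend on $g$. Uniform statements are proved along an arbitrary sequence of pairs $(n,k)$ with $n\to\infty$ and $k\leq3n/4$, and we pass to subsequences freely. We write $a\asymp b$ if $a=O(b)$ and $b=O(a)$.

The letters $x,u,t$ are variables, and $z=t^2$. Even and odd parts of series are taken with respect to $t$. We write $F\ll G$ if each coefficient of $F$ is bounded in absolute value by the corresponding coefficient of $G$. The \emph{series} of quantities $a(T)$ depending on the size of a finite set $T$ is $\sum_j a(\{1,\dots,j\})x^j/j!$.

\section{Preliminaries}

This section expresses the Poincar\'e polynomials as a finite sum over cores and records the bounds on its terms that we need later.

\subsection{Weights} For a smooth Deligne--Mumford stack $Z$, put
\[
P(Z)=\sum_{i,w}(-1)^{i+w}\dim\gr^W_wH^i(Z)\,t^w,
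\]
and let $P^+(Z)$ be the same sum without signs. Both are multiplicative, and both equal the Poincar\'e polynomial if $Z$ is proper \cite{Deligne}. For an automorphism $\gamma$ of finite order, replacing dimensions by traces gives $P^\gamma(Z)\ll P^+(Z)$.

If $Z$ is partitioned into smooth locally closed pieces $Z_a$, then Poincar\'e duality and additivity with compact supports give
\begin{equation}\label{eq:additive}
P(Z)=\sum_a z^{\operatorname{codim}Z_a}P(Z_a).
\end{equation}
It suffices that each piece be the bijective image of a smooth stack, on coarse spaces. If $\gamma$ permutes the pieces, the formula holds for $P^\gamma$, with the sum taken over the pieces that $\gamma$ preserves.

\begin{theorem}[\cite{AC,BFP,CLP}]\label{thm:odd}
The group $H^i(\Mb_{r,m})$ vanishes for odd $i\leq9$. The group $H^{11}(\Mb_{r,m})$ vanishes for $r\neq1$ and has dimension $2\binom{m-1}{10}$ for $r=1$.
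\end{theorem}

\begin{corollary}\label{cor:odd}
Let $U\subseteq\Mb_{r,m}$ be the complement of a union of boundary divisors. For odd $w\leq11$, the group $\gr^W_wH^*(U)$ is $H^w(\Mb_{r,m})$, placed in degree $w$.
\end{corollary}
\begin{proof}
The other terms of weight $w$ in Deligne's spectral sequence are summands of sums of groups $H^{w-2e}$ of products of moduli spaces of stable curves, with $e\geq1$. These vanish by Theorem \ref{thm:odd}.
\end{proof}

Let $\mathcal{C}\to\M_{r,m}$ be the universal smooth curve, with $m\geq1$, and let $\V$ be its relative $H^1$. Let $\mathcal{C}^\circ$ be the complement of the $m$ sections. Its relative cohomology is $\Q$ in degree $0$ and an extension of $\Q(-1)^{m-1}$ by $\V$ in degree $1$. We use throughout that Leray spectral sequences respect mixed Hodge structures \cite{Saito}. Put
\[
P_j=\sum_{i,w}(-1)^{i+j+w}\dim\gr^W_wH^i(\M_{r,m};\V^{\otimes j})\,t^w,
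\]
and define $P_j^+$ without signs.

\begin{lemma}\label{lem:local}
Fix $r$ and $m$. Then $P^+_j(1)=O((2r+1)^j)$, and every exponent $w$ occurring in $P_j^+$ satisfies $j\leq w\leq 2j+O(1)$. If $w$ is odd, then $w\geq11$. If $w=11$, then $j\leq10$.
\end{lemma}
\begin{proof}
A finite cover of $\M_{r,m}$ has the homotopy type of a finite complex, which gives the first bound. The group $H^i(\M_{r,m};\V^{\otimes j})$ is a summand of $H^{i+j}$ of the fiber power $\mathcal{C}^j$, so its weights lie in $[i+j,2i+2j]$.

The preimage $U$ of $\M_{r,m}$ in $\Mb_{r,m+j}$ maps properly and birationally to $\mathcal{C}^j$. Hence $H^*(\mathcal{C}^j)$ injects into $H^*(U)$, and Corollary \ref{cor:odd} excludes odd $w<11$. Finally, $w=j=11$ would force $i=0$, but $\V^{\otimes11}$ has no invariants.
\end{proof}

\begin{lemma}\label{lem:polynomial}
For $r\leq g$ and $m\leq 2n$, the part of $H^*(\M_{r,m})$ of weight at most $w$ has dimension at most $n^{O(w+1)}$.
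\end{lemma}
\begin{proof}
We may assume $m\geq3$. Forget points one at a time down to $\M_{r,3}$. The Leray spectral sequences bound the cohomology by that of $\M_{r,3}$ with coefficients in tensor products of $m-3$ factors. Each factor is $\Q$, $\V$, or one of fewer than $m$ copies of $\Q(-1)$. In weight at most $w$, at most $w$ factors differ from $\Q$. The total rank of these local systems is at most $(1+m(2g+m))^w$.
\end{proof}

Let $Z$ be an open union of strata in a product of moduli spaces of stable curves. Define its \emph{defect} $\delta(Z)$ to be the polynomial whose coefficient of $t^i$ is the codimension in $W_iH^i(Z)$ of the span of the stratum classes. By the K\"unneth formula,
\begin{equation}\label{eq:leibniz}
\delta(Z\times Z')\ll\delta(Z)P^+(Z')+P^+(Z)\delta(Z').
\end{equation}
Stratum classes span $H^*(\Mb_{0,m})$ \cite{Keel}, and $W_iH^i(Z)$ is a quotient of $H^i$ of a smooth compactification. Thus the defect vanishes in genus $0$.

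\begin{lemma}\label{lem:defect}
Suppose that $\Mb_{g,n}$ is partitioned into unions of strata $Z'_1,Z'_2,\dots$ such that each $Z_1'\cup\dots\cup Z'_a$ is closed. Suppose that $Z'_a$ receives a finite surjective gluing map from a stack $Z_a$ as above. Then
\[
\delta(\Mb_{g,n})\ll\sum_az^{\operatorname{codim}Z'_a}\delta(Z_a).
\]
\end{lemma}
\begin{proof}
For a closed subspace and its complement, the localization sequence in Borel--Moore homology is right exact on lowest weights. Stratum classes on the open part lift to stratum classes, so the codimension of their span is subadditive. Pushforward along $Z_a\to Z'_a$ is surjective on lowest weights and sends stratum classes to multiples of stratum classes. Now apply Poincar\'e duality on $Z_a$ and on $\Mb_{g,n}$.
\end{proof}

\subsection{Rational tails} Put
\begin{align*}
A(u,z)&=\sum_{j\geq3}(z+\dots+z^{j-2})\frac{u^j}{j!},\\
X(u,z)&=u-A(u,z)=\frac{e^{zu}-1}{z(1-z)}-\frac{z(e^u-1)}{1-z}.
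\end{align*}
Define $L=L(x,z)$ by $L=x+A(L,z)$. It has non-negative coefficients, and its derivative in $x$ is
\begin{equation}\label{eq:derivative}
L'=\frac1{X_u(L,z)},\qquad\text{where}\quad X_u=\frac{e^{zu}-ze^u}{1-z}.
\end{equation}
The functional equation for the genus $0$ Poincar\'e polynomials \cite{Manin} reads
\begin{equation}\label{eq:genus0}
e^L=1+x+\sum_{j\geq2}P(\Mb_{0,j+1})\frac{x^j}{j!}.
\end{equation}

For a family $C$ of smooth curves over a smooth base, not necessarily proper, let $C[T]$ be the relative Fulton--MacPherson space \cite{FM}. It is an iterated blow-up of the fiber power $C^T$ along diagonals.

\begin{proposition}[\cite{FM,Li}]\label{prop:FM}
The mixed Hodge structure $H^*(C[T])$ is a direct sum indexed by rooted forests with leaf set $T$, in which each internal vertex with $j$ children has a label in $\{1,\dots,j-2\}$. A forest with $p$ trees and label sum $a$ contributes $H^{*-2a}(C^p)(-a)$.
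\end{proposition}

The decomposition is stated in \cite{Li} for Chow groups and motives. Its proof iterates the blow-up formula, which holds equally for mixed Hodge structures. For our stacks, one passes to a finite Galois cover of the base and takes invariants. Since $L$ enumerates the trees in question, the series of $P(C[T])$ is $\sum_pP(C^p)L^p/p!$, and likewise for $P^+$.

Write $Y_{r,m}(T)=\mathcal{C}^\circ[T]$. This is the open substack of $\Mb_{r,m+|T|}$ on which forgetting $T$ yields a smooth curve and sends no point of $T$ to one of the other $m$ points. Define
\[
\Psi_{r,m}(u,t)=e^{-(m-1)zu}\sum_jP_j\frac{u^j}{j!},\qquad
\Psi^+_{r,m}(u,t)=e^{(m-1)zu}\sum_jP^+_j\frac{u^j}{j!}.
\]
By Lemma \ref{lem:local}, each has the form $\Omega(tu,t)$ with $\Omega$ entire and $\Omega(0,0)=1$.

\begin{lemma}\label{lem:vertex}
The series of $P(Y_{r,m}(T))$ is $e^L\Psi_{r,m}(L,t)$. The series of $P^+(Y_{r,m}(T))$ and $\delta(Y_{r,m}(T))$ are bounded coefficientwise by $e^L\Psi^+_{r,m}(L,t)$ and $e^L(\Psi^+_{r,m}(L,t)-1)$, respectively.
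\end{lemma}
\begin{proof}
The first two claims follow from Proposition \ref{prop:FM} and the Leray spectral sequence for $(\mathcal{C}^\circ)^p\to\M_{r,m}$.

For $|T|\geq2$, the fiber of $\mathcal{C}^\circ[T]$ over a point of the small diagonal is $\Mb_{0,|T|+1}$. A stratum class of this fiber is a product of boundary divisors indexed by a nested family of proper subsets of $T$. It is therefore the restriction of the corresponding stratum class of $Y_{r,m}(T)$. Thus the span of the latter classes surjects onto $H^*(\Mb_{0,|T|+1})$. By \eqref{eq:genus0}, the series of this span is at least $e^L$ coefficientwise, which gives the third claim.
\end{proof}

We need two cases explicitly:
\begin{equation}\label{eq:special}
\Psi_{0,3}=e^{-2zu},\qquad \Psi_{1,1}^{\mathrm{odd}}=t^{11}u^{10}S(zu^2).
\end{equation}
The first is clear. For the second, $\Sym^a\V(-b)$ occurs in $\V^{\otimes j}$, where $j=a+2b$, with multiplicity $j!(a+1)/(b!(a+b+1)!)$. By Eichler--Shimura theory, the odd weight part of $H^*(\M_{1,1};\Sym^a\V)$ has dimension $2s_{a+2}$ and lies in degree $1$ and weight $a+1$. Summing gives \eqref{eq:special}.

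\subsection{Cores} Put $N=n-3$ and $F_g=\sum_NP(\Mb_{g,N+3})x^N/N!$. A \emph{core} is a stable graph $\Theta$ of genus $g$ with three labelled legs. We write $v$ for its number of vertices, $h$ for its first Betti number, and $s$ for its total number of edges and legs. Let $\Psi_\Theta$ be the product over its vertices of $\Psi_{r,m}$, where $r$ is the genus and $m$ the valence, and define $\Psi^+_\Theta$ likewise. Set
\begin{align*}
F_\Theta&=\frac{1}{|\Aut\Theta|}\,z^{h-1}(ze^L)^v(e^{zL}L')^s\,\Psi_\Theta(L,t),\\
F^+_\Theta&=z^{h-1}(ze^L)^v(e^{zL}L')^s\,\Psi^+_\Theta(L,t).
\end{align*}

\begin{proposition}\label{prop:cores}
We have $F_g=\sum_\Theta(F_\Theta+E_\Theta)$, where
\[
E_\Theta\ll z^{h-1}(ze^L)^v\bigl(1+ze^{(1+z)L}\bigr)(e^{zL}L')^{s-1}\,\Psi^+_\Theta(L,t).
\]
\end{proposition}
\begin{proof}
Forgetting the last $N$ points of a stable curve gives a curve whose dual graph is a core $\Theta$. Each forgotten point maps to a non-special point of a component, to a node, or to one of the three marked points. This defines a function $\varphi$ from $\{1,\dots,N\}$ to the vertices, edges, and legs of $\Theta$. We partition $\Mb_{g,n}$ by the isomorphism class of $(\Theta,\varphi)$.

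The corresponding piece is the image of
\[
Z_{\Theta,\varphi}=\prod_{\text{vertices }p}Y_{r(p),m(p)}(\varphi^{-1}p)\times\prod_{e}\Mb_{0,|\varphi^{-1}e|+2},
\]
where $e$ runs over the edges and legs in the image of $\varphi$. On coarse spaces, the quotient of $Z_{\Theta,\varphi}$ by the stabilizer of $\varphi$ in $\Aut\Theta$ maps bijectively to the piece. The codimension is the number of edges of $\Theta$, namely $h+v-1$, plus the number of occupied edges and legs.

The stack $Z_{\Theta,\varphi}$ is open in a product of proper moduli spaces. A point of its complement glues to a curve whose core has more edges, or to one with the same core and more points on edges and legs. Hence $Z_{\Theta,\varphi}$ is finite over its image, and the pieces can be ordered as in Lemma \ref{lem:defect}.

By \eqref{eq:additive} and averaging over stabilizers, the pieces with core $\Theta$ contribute
\[
\frac1{|\Aut\Theta|}\sum_{\gamma\in\Aut\Theta}\ \sum_{\varphi:\,\gamma\varphi=\varphi}z^{\operatorname{codim}}P^\gamma(Z_{\Theta,\varphi}).
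\]
For $\gamma=1$, the series is a product. Vertices contribute according to Lemma \ref{lem:vertex}. By \eqref{eq:derivative} and \eqref{eq:genus0}, each edge or leg contributes
\[
1+z\sum_{j\geq1}P(\Mb_{0,j+2})\frac{x^j}{j!}=1+z(e^LL'-1)=e^{zL}L'.
\]
This gives $F_\Theta$.

If $\gamma\neq1$, then $\gamma$ moves or reverses some edge. A moved edge is unoccupied and contributes $1$. On a reversed edge occupied by $T$, the automorphism exchanges the two attaching points in $\Mb_{0,|T|+2}$. It preserves no stratum in which these points lie on different components, because it reverses the ordered partition of $T$ along the chain between them.

The trace may therefore be computed on the open locus $U$ where the two points share a component. We have $U\times\mathbb{G}_m\cong\mathbb{G}_m[T]$, so Proposition \ref{prop:FM} bounds the contribution of this edge by $1+ze^{(1+z)L}$. Bounding the trace on the product of the remaining factors by $P^+$ gives the estimate for $E_\Theta$.
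\end{proof}

\subsection{The critical point} The functions of the introduction arise from the identities
\begin{equation}\label{eq:critical}
X_u(\lambda,q)=0,\qquad X(\lambda,q)=\rho,\qquad X_{uu}(\lambda,q)=-\tau,\qquad qe^\lambda=\tau.
\end{equation}
Put $B=A/u$ and $b=B(\lambda,q)$. Since $3B\ll A_u$ and $A_u(\lambda,q)=1$, we have $b\leq1/3$ and $\rho=\lambda(1-b)>0$.

\begin{lemma}\label{lem:parameters}
The function $\kappa$ has positive derivative and maps $(0,\infty)$ onto $(0,1)$. As $q\to0$,
\[
\tau\to1,\qquad \lambda=\log\frac1q+O(q\lambda),\qquad \rho=\lambda-1+O(q\lambda^2),
\]
\[
\kappa\rho=1+O(q\lambda^2),\qquad\sigma\rho\to1.
\]
\end{lemma}
\begin{proof}
Where $B<1$, we have $-\log X(e^a,e^c)=-a+\sum_{j\geq1}B(e^a,e^c)^j/j$. The sum is a positive combination of exponentials of linear forms spanning $\mathbb{R}^2$, so the Hessian is positive definite. The critical value in $a$ is $-\log\rho(e^c)$. Its second derivative $q\kappa'$ is a Schur complement of this Hessian, and so is positive.

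The estimates follow from $\rho=-1+\sum_{j\geq1}q^{j-1}\lambda^j/j!$ on applying $q\,d/dq$ at most twice. Finally, $\rho(1/q)=q\rho(q)$, so $\kappa(1/q)=1-\kappa(q)$.
\end{proof}

In our range, $q$ is therefore bounded above, and
\begin{equation}\label{eq:sizes}
\tau\asymp1,\qquad\lambda\asymp\rho\asymp1/\sigma\asymp n/K,\qquad\nu\asymp K.
\end{equation}
If $q\to0$, then $\nu\sim K$ and $n/K=\lambda-1+o(1)$.

\begin{lemma}\label{lem:low}
If $k\leq(1-\epsilon)n/\log n$, then the right-hand sides in Theorem \ref{thm:main} are asymptotic to those in Corollary \ref{cor:low}.
\end{lemma}
\begin{proof}
Here $q\to0$ and $\lambda\geq(1+\epsilon/2)\log n$ eventually, so $nq\lambda^2\to0$. Lemma \ref{lem:parameters} gives $\rho^n\sim(n/K)^n$, $q^{-K}\sim e^{n+K}$, and $\sigma\sim K/n$. By Stirling's formula for $n!$, we obtain $D\sim K^{n+K-2}/K!$. Since $\Lambda=o(K)$, only the terms with $h=0$ matter. Lastly, $\tau^2\nu\lambda^{10}S(q\lambda^2)\sim2K(n/K)^{10}/10!$.
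\end{proof}

\section{Strata dominate}

We now discard the contributions of slower growth. There are two ranges, separated at $K=n^{1/3}$. In the first, what remains can be counted at once.

\subsection{Thick trees} Call a stable graph of genus $g$ with $n$ legs a \emph{thick tree} if it is a tree with $K$ vertices, each carrying at least three legs. Such a graph has no nontrivial automorphisms.

\begin{proposition}\label{prop:trees}
Theorems \ref{thm:main} and \ref{thm:strata} hold in the range $K\leq n^{1/3}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:low}, it suffices to prove the formulas of Corollary \ref{cor:low} and the assertion about stratum classes. We may assume $k\geq1$. Apply \eqref{eq:additive} to the stratification by dual graphs. Only graphs with at most $k$ edges contribute in degree $2k$. The same holds in degree $2k+11$, because open strata have no odd weights below $11$.

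Such a graph has at most $K$ vertices, with equality only for a tree. If it is not a thick tree, then all but at most two of its legs lie on at most $k$ vertices. There are at most $n^{O(K)}k^n$ such graphs, and each contributes at most $n^{O(K)}$ in absolute value by Lemma \ref{lem:polynomial}. Their total contribution is at most
\[
n^{O(K)}k^n\leq n^{O(K)}e^{-n/K}K^n=o\bigl(K^{n+K-2}/K!\bigr).
\]

To count thick trees, label their vertices. There are $K^{K-2}$ trees, $\binom{k+g}{g}$ assignments of genera, and $(1-o(1))K^n$ assignments of legs. Each thick tree arises $K!$ times and contributes $1$ in degree $2k$, which proves the even formula. Thick trees contribute nothing to the defect in this degree, so Lemma \ref{lem:defect} gives Theorem \ref{thm:strata} in this range.

In degree $2k+11$, Corollary \ref{cor:odd} shows that a thick tree contributes $2\binom{m-1}{10}$ for each vertex of genus $1$ and valence $m$. There are $K\binom{k+g-2}{g-1}$ ways to choose this vertex and the remaining genera. For a uniformly random assignment of legs, $m$ differs by at most $K=o(n/K)$ from a binomial variable of mean $n/K$. The average of $\binom{m-1}{10}$ is thus asymptotic to $(n/K)^{10}/10!$, and the assignments that are not thick are negligible as before. Multiplying by $K^{n+K-2}/K!$ gives the odd formula.
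\end{proof}

\subsection{Smallness modulo strata} From now on, $K>n^{1/3}$. Passing to a subsequence, we assume that $q$ converges. For an entire function $f(u,z)$, let $\|f\|$ be the maximum of $|f|$ on $|u|\leq\lambda$, $|z|\leq q$. The following estimate is proved in Section \ref{section:saddle}.

\begin{lemma}\label{lem:bound}
For fixed $s\geq1$, uniformly in $f$,
\[
N!\,[x^Nz^K]\,f(L,z)(L')^s=O\bigl(\|f\|\,\nu^{(s-3)/2}D\bigr).
\]
\end{lemma}

Put $R_g=\sum_{h=0}^gq^h\nu^{g+h/2}$ and $R_{-1}=0$. By \eqref{eq:sizes}, the right-hand sides in Theorem \ref{thm:main} have orders $DR_g$ and $D\lambda^{10}\nu R_{g-1}$, respectively.

\begin{definition}
A series $F(x,t)$ is \emph{small} if
\[
N![x^Nt^{2k}]F=o(DR_g)\qquad\text{and}\qquad N![x^Nt^{2k+11}]F=o(D\lambda^{10}\nu R_{g-1}).
\]
A core is \emph{maximal} if each of its vertices has type $(r,m)=(0,3)$ or $(1,1)$.
\end{definition}

\begin{lemma}\label{lem:small}
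Every $E_\Theta$ is small. If $\Theta$ is not maximal, then $F_\Theta^+$ and $F_\Theta$ are small.
\end{lemma}
\begin{proof}
The stratum of $\Theta$ in $\Mb_{g,3}$ has dimension $3g-(s-3)=\sum(3r-3+m)$. By stability, $3r-3+m\geq r$, with equality exactly for the types $(0,3)$ and $(1,1)$. Since $\sum r=g-h$, we obtain
\[
s-3\leq2g+h,
\]
with equality exactly when $\Theta$ is maximal.

We have $\|ze^u\|=\|e^{zu}\|=\tau$. Since $\sqrt q\lambda$ is bounded, the even part of $\Psi_\Theta^+$ has bounded norm. Its odd part vanishes if $h=g$. In general, Lemma \ref{lem:local} shows that the odd part consists of terms $t^{11}u^j$ with $j\leq10$ and terms of order at least $13$ in $(tu,t)$. Hence
\[
\|t^{-11}(\Psi^+_\Theta)^{\mathrm{odd}}\|=O(\lambda^{10}+q\lambda^{13})=O(\lambda^{10}).
\]
Apply Lemma \ref{lem:bound} to the even part of $zF_\Theta^+$ and to $t^{-11}$ times its odd part. The two relevant coefficients of $F^+_\Theta$, multiplied by $N!$, are $O(q^h\nu^{(s-3)/2}D)$ and $O(\lambda^{10}q^h\nu^{(s-3)/2}D)$, and the second vanishes if $h=g$. The same bounds hold for $E_\Theta$ with $s-1$ in place of $s$. In each case of the lemma, we gain a factor $\nu^{-1/2}\to0$.
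\end{proof}

\begin{proposition}\label{prop:dominate}
The span of the stratum classes has codimension $o(DR_g)$ in $H^{2k}(\Mb_{g,n})$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:defect} to the partition in Proposition \ref{prop:cores}. The contribution of a core $\Theta$ is bounded by $F^+_\Theta$, so we need only consider maximal cores. If $h=g$, then every factor of $Z_{\Theta,\varphi}$ has genus $0$, and the defect vanishes.

Suppose $h<g$. The contribution is $O(q^h\nu^{g+h/2}D)$, which is $o(DR_g)$ if $q$ has a positive limit. If $q\to0$, then \eqref{eq:leibniz} and Lemma \ref{lem:vertex} bound the contribution by a sum of $g-h$ series. Each is obtained from $F^+_\Theta$ by replacing one factor $\Psi^+_{1,1}$ with $\Psi^+_{1,1}-1$. Since $\Psi^+_{1,1}(\lambda,\sqrt q)\to1$, Lemma \ref{lem:bound} now gives $o(q^h\nu^{g+h/2}D)$.
\end{proof}

\section{Saddles and strata}

\subsection{Proof of Lemma \ref{lem:bound}}\label{section:saddle} We prove the bound together with an asymptotic refinement. Let $(J,I)$ be the random pair with
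\[
\Pr(J=j-1,\ I=i)=\frac{q^i\lambda^{j-1}}{j!\,b}\qquad(1\leq i\leq j-2).
\]
Then
\begin{equation}\label{eq:moment}
B(\lambda e^a,qe^c)=b\,\E\, e^{aJ+cI},\qquad A_u(\lambda e^a,qe^c)=b\,\E\,(J+1)e^{aJ+cI}.
\end{equation}
Put $\mu=nb/(1-b)$. The equations $A_u(\lambda,q)=1$ and $\rho'=-A_z(\lambda,q)$ give
\[
\mu\,\E J=n,\qquad\mu\,\E I=K.
\]
Let $\tilde J=(J-I/\kappa)/\sqrt\lambda$.

\begin{lemma}\label{lem:moments}
For $q$ bounded above, each moment of $I$, $\tilde J$, and $b(J+1)$ is bounded. Moreover, there is $c_0>0$ such that, for real $\alpha$ and $\beta$,
\begin{enumerate}
\item $\E(\alpha\tilde J+\beta I)^2\geq c_0(\alpha^2+\beta^2)$;
\item $\E\bigl(1-\cos(\alpha\tilde J+\beta I)\bigr)\geq c_0\min(1,\alpha^2+\beta^2)$ if $|\alpha|\leq\pi\sqrt\lambda$ and $|\beta|\leq\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The support of $(J,I)$ contains $(2,1)$, $(3,1)$, and $(3,2)$, which generate $\mathbb{Z}^2$. On compact subsets of $q>0$, the moment bounds and (1) follow by continuity.

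As $q\to0$, we have $\lambda b=\lambda-\rho\to1$. The probability above is therefore $(1+o(1))q^{i-1}e^{-\lambda}\lambda^j/j!$, uniformly in $i$ and $j$. Up to an error $o(1)$ in total variation, $I=1$ and $J+1$ is Poisson of mean $\lambda$. The event $I\geq2$ contributes $O(q\lambda^{O(1)})=o(1)$ to each moment in question. Since $1/\kappa=\lambda-1+o(1)$, the moments are bounded, and $(\tilde J,I)$ converges with all moments to the pair formed by a standard normal variable and the constant $1$. This proves (1).

In a fixed neighborhood of the origin, (2) follows from (1) and the fourth moment bounds. Suppose that (2) fails outside this neighborhood. Then $\E e^{\mathrm{i}(\alpha\tilde J+\beta I)}\to1$ along a sequence in which $q$ converges and $(\alpha,\beta)$ stays away from $0$. If $q$ has a positive limit, the description of the support and the ranges of $\alpha,\beta$ force $(\alpha,\beta)\to0$. If $q\to0$, the modulus of this expectation is
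\[
e^{-\lambda(1-\cos(\alpha/\sqrt\lambda))}+o(1)\leq e^{-2\alpha^2/\pi^2}+o(1),
\]
so $\alpha\to0$. The expectation is then $e^{\mathrm{i}\beta}+o(1)$, so $\beta\to0$. Both cases are contradictions.
\end{proof}

In particular, $\mu\asymp K$. For real $\alpha$ and $\beta$, put
\begin{equation}\label{eq:contour}
a=\frac{\mathrm{i}\alpha}{\sqrt{\lambda\mu}},\qquad c=\frac{-1+\mathrm{i}\beta}{\sqrt\mu}-\frac a\kappa,\qquad(u,z)=(\lambda e^a,qe^c).
\end{equation}
The rectangle $|\alpha|\leq\pi\sqrt{\lambda\mu}$, $|\beta|\leq\pi\sqrt\mu$ parametrizes the torus $|u|=\lambda$, $|z|=qe^{-1/\sqrt\mu}$.

\begin{definition}
An entire function $f(u,z)$, which may depend on $(n,k)$, is \emph{steady} if $\|f\|=O(1)$ and $f(u,z)-f(\lambda,q)\to0$ for each fixed $(\alpha,\beta)$ in \eqref{eq:contour}.
\end{definition}

\begin{proposition}\label{prop:saddle}
Lemma \ref{lem:bound} holds. If $f$ is steady, then
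\[
N!\,[x^Nz^K]\,f(L,z)(L')^s=\left(\frac{\sqrt{2\pi}\,f(\lambda,q)}{\tau^2\,2^{s/2}\Gamma(s/2)}+o(1)\right)\nu^{(s-3)/2}D.
\]
\end{proposition}
\begin{proof}
The substitution $x=X(u,z)$ in a formal residue shows that the coefficient of $x^Nz^K$ is
\[
[u^Nz^K]\,f(u,z)\,(1-A_u)^{1-s}(1-B)^{-N-1}.
\]
Every term of $A$ is divisible by $z$. On the closed polydisc bounded by our torus, we therefore have $|B|\leq1/3$ and $|A_u|\leq e^{-1/\sqrt\mu}$. By Cauchy's formula, the coefficient is
\begin{equation}\label{eq:cauchy}
\frac{\lambda\rho^{-N-1}q^{-K}}{(2\pi)^2}\iint f\,X_u^{1-s}\,\frac u\lambda\left(\frac X\rho\right)^{-N-1}e^{-Kc}\,\frac{d\alpha\,d\beta}{\mu\sqrt\lambda}.
\end{equation}

\emph{Step 1: a bound on the integrand.} Put $\Xi=\mathrm{i}\alpha\tilde J+(-1+\mathrm{i}\beta)I$ and $M=\E e^{\Xi/\sqrt\mu}$. Since $aJ+cI=\Xi/\sqrt\mu$, equation \eqref{eq:moment} gives
\[
\frac X\rho=e^a\left(1+\frac\mu n(1-M)\right).
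\]
For $0\leq y\leq1$, we have $1-y\cos\theta\geq(1-\cos\theta)/2$. Lemma \ref{lem:moments}(2) thus gives
\[
\mu(1-\operatorname{Re}M)\geq\frac{c_0}2\min(\mu,\alpha^2+\beta^2).
\]
Since $\mu/n\leq1/2$ and $|M|\leq1$, it follows that $|X/\rho|^{-N-1}\leq e^{-c_1\min(\mu,\alpha^2+\beta^2)}$ for some $c_1>0$.

The factor $|e^{-Kc}|=e^{K/\sqrt\mu}$ is unbounded, so we need to refine this estimate. Let $M_0=\E e^{-I/\sqrt\mu}$ and $X_0$ be the values at $\alpha=\beta=0$. Put $Q=\min(\mu,\alpha^2+\beta^2)$ and $\theta=(\alpha\tilde J+\beta I)/\sqrt\mu$. The moment bounds give $\mu\,\E\, I(1-\cos\theta)=O(Q)$. Hence, for large $\mu$,
\[
\mu(M_0-\operatorname{Re}M)\geq\mu\,\E\left(1-\frac I{\sqrt\mu}\right)(1-\cos\theta)\geq\frac{c_0}2Q.
\]
As $1\leq X_0/\rho\leq3/2$, we get $|X|/X_0\geq1+c_0Q/3n$. Also, $1-M_0=\E I/\sqrt\mu+O(1/\mu)$, so $(N+1)\log(X_0/\rho)=K/\sqrt\mu+O(1)$. Therefore, after decreasing $c_1$,
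\begin{equation}\label{eq:dominated}
\left|(X/\rho)^{-N-1}e^{-Kc}\right|=O(e^{-c_1Q}),\qquad|X_u|\geq\frac1{2\sqrt\mu}.
\end{equation}

The rectangle has area $O(\mu\sqrt\lambda)$. Since $\mu\asymp K>n^{1/3}$ and $\lambda=O(n)$, we have $\mu\sqrt\lambda\,e^{-c_1\mu}\to0$. Thus the integral in \eqref{eq:cauchy} is $O(\|f\|\mu^{(s-3)/2}\lambda^{-1/2})$. Since $K\to\infty$,
\begin{equation}\label{eq:D}
D\sim\frac{N!\sqrt\tau\,\rho^{-N-3/2}q^{-K}}{2\pi\sigma}\asymp N!\,\lambda^{1/2}\rho^{-N-1}q^{-K}.
\end{equation}
This proves Lemma \ref{lem:bound}.

\emph{Step 2: expansion near the saddle.} Put $\Phi(a,c)=-n\log(X/\rho)-Kc$, and let $H(a,c)$ be its Hessian form at the origin. We have $na+Kc=\sqrt\mu\,\E\Xi$ and $\operatorname{Re}\Xi\leq0$. For fixed $(\alpha,\beta)$, Taylor's formula and the moment bounds give
\begin{align*}
\Phi&=\tfrac12H+O(\mu^{-1/2}),& H&=\E\,\Xi^2+\frac\mu n(\E\Xi)^2,\\
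X_u&=\frac\eta{\sqrt\nu}+O(\mu^{-1}),&\frac\eta{\sqrt\nu}&=-\frac{b\,\E(J+1)\Xi}{\sqrt\mu}.
\end{align*}
The last equation defines $\eta$, a real linear form in $(a,c)$. On the contour, $\operatorname{Re}\eta$ is constant and at least $\sqrt{\nu/\mu}$. By Lemma \ref{lem:moments}(1), $|e^{H/2}|$ is bounded by a fixed Gaussian in $(\alpha,\beta)$. Also, $u/\lambda\to1$ and $X/\rho\to1$ pointwise.

By \eqref{eq:dominated} and dominated convergence, for steady $f$ we may replace the integrand in \eqref{eq:cauchy} by $f(\lambda,q)(\eta/\sqrt\nu)^{1-s}e^{H/2}$ and the rectangle by $\mathbb{R}^2$. After multiplication by $N!$, the error is $o(\nu^{(s-3)/2}D)$.

\emph{Step 3: evaluation.} By \eqref{eq:critical}, we have $\partial\eta/\partial a=-\lambda\tau\sqrt\nu$. The linear part of $\Phi_a=-nuX_u/X$ is $-\lambda\tau\sqrt\nu\,\eta$. Hence $H-\eta^2$ does not depend on $a$. Along the curve $X_u=0$, we have $\Phi=-n\log(\rho(qe^c)/\rho(q))-Kc$, whose second derivative at $0$ is $n\sigma^2$. It follows that
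\[
H=\eta^2+n\sigma^2c^2.
\]
The measure in \eqref{eq:cauchy} is $d\operatorname{Im}a\,d\operatorname{Im}c$. Change variables from $a$ to $\eta$, and use
\[
\frac1{2\pi\mathrm{i}}\int\eta^{1-s}e^{\eta^2/2}d\eta=\frac1{2^{s/2}\Gamma(s/2)},\qquad
\frac1{2\pi\mathrm{i}}\int e^{n\sigma^2c^2/2}dc=\frac1{\sqrt{2\pi n}\,\sigma}.
\]
Both integrals are over vertical lines, the first with $\operatorname{Re}\eta>0$. The first is Hankel's formula in the variable $\eta^2/2$. The main term of \eqref{eq:cauchy} is therefore
\[
\frac{f(\lambda,q)\,\rho^{-N-1}q^{-K}\nu^{(s-2)/2}}{\tau\,2^{s/2}\Gamma(s/2)\sqrt{2\pi n}\,\sigma}.
\]
Comparing with \eqref{eq:D} and using $\nu=n/\tau\rho$ gives the result.
\end{proof}

Products of steady functions are steady. The next lemma supplies all the factors we need.

\begin{lemma}\label{lem:steady}
The functions $ze^u$ and $u/\lambda$ are steady, as is the even part of $\Omega(tu,t)$ for any entire $\Omega$. If $K/\sqrt n\to\infty$, then $z/q$ is steady.
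\end{lemma}
\begin{proof}
All of the norms are bounded. For fixed $(\alpha,\beta)$, we have $a\to0$ and $c=O(\sqrt{\lambda/\mu})=O(\sqrt n/K)$. This proves the claims about $u/\lambda$ and $z/q$. If $q$ has a positive limit, the other claims follow by continuity.

If $q\to0$, then $\Omega(tu,t)\to\Omega(0,0)$ uniformly on the polydisc. Moreover, $ze^u=\tau\exp(c+\lambda(e^a-1))$, and the exponent is $(\lambda-1/\kappa)a+O(\mu^{-1/2})=o(1)$.
\end{proof}

\subsection{Counting strata} It remains to add up the contributions of the maximal cores.

\begin{lemma}\label{lem:wright}
Let $\ell=g-h$ and $s=3h+2\ell+3$. Summing over the maximal cores with first Betti number $h$, we have
\[
\frac{\sqrt{2\pi}}{2^{s/2}\Gamma(s/2)}\sum_\Theta\frac1{|\Aut\Theta|}=\frac{w_h}{\ell!}.
\]
\end{lemma}
\begin{proof}
Label the $\ell$ vertices of genus $1$ and regard them as legs. Then $\ell!$ times the sum is the number $c_{h,\ell}$ of connected trivalent graphs with first Betti number $h$ and $\ell+3$ labelled legs, weighted by $1/|\Aut|$. Such a graph has $s$ edges and legs, and a new leg can be attached to the middle of any of them. Thus $c_{h,\ell+1}=s\,c_{h,\ell}$. The quantity $2^{s/2}\Gamma(s/2)$ is also multiplied by $s$ when $\ell$ increases by $1$. The claim reduces to the case $\ell=0$, which is the definition of $w_h$.
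\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:trees}, we may assume that $K>n^{1/3}$. We may also assume that $q$ converges and that $K/\sqrt n$ either is bounded or tends to infinity. By Proposition \ref{prop:cores} and Lemma \ref{lem:small}, the series $F_g$ differs by a small series from the sum of the $F_\Theta$ with $\Theta$ maximal.

A maximal core has $\ell=g-h$ vertices of genus $1$ and $2h+\ell+1$ of genus $0$, and $s=3h+2\ell+3$. Writing $\Psi=\Psi_{1,1}$, equation \eqref{eq:special} gives
\[
|\Aut\Theta|\,zF_\Theta=z^h\,f_h(L,z)\,\Psi(L,t)^\ell\,(L')^s,\qquad f_h=(ze^u)^{2h+2\ell+1}e^{(1-h)zu}.
\]
The function $f_h$ is steady, and $f_h(\lambda,q)=\tau^{h+2\ell+2}$. Write
\[
\Psi^\ell=\Sigma_\ell+t^{11}u^{10}S(zu^2)\,\Pi_\ell,\qquad
\Pi_\ell=\sum_{j\text{ odd}}\binom\ell j(\Psi^{\mathrm{even}})^{\ell-j}(\Psi^{\mathrm{odd}})^{j-1},
\]
where $\Sigma_\ell$ is the even part. By Lemma \ref{lem:steady}, the functions $\Sigma_\ell$, $\Pi_\ell$, and $(u/\lambda)^{10}S(zu^2)$ are steady.

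If $K/\sqrt n\to\infty$, then $(z/q)^h$ is steady too. Proposition \ref{prop:saddle} and Lemma \ref{lem:wright} then give
\begin{align*}
\frac{\dim H^{2k}(\Mb_{g,n})}D&=\sum_{h+\ell=g}w_h\Lambda^h\frac{(\tau^2\nu)^\ell}{\ell!}\Sigma_\ell(\lambda,q)+o(R_g),\\
\frac{\dim H^{2k+11}(\Mb_{g,n})}{D\lambda^{10}S(q\lambda^2)}&=\sum_{\substack{h+\ell=g\\ \ell\geq1}}w_h\Lambda^h\frac{(\tau^2\nu)^\ell}{\ell!}\Pi_\ell(\lambda,q)+o(\nu R_{g-1}).
\end{align*}
These formulas also hold if $K=O(\sqrt n)$. In that case, $q=\tau e^{-\lambda}$ decays faster than any power of $n$. By Lemma \ref{lem:bound}, the cores and the displayed terms with $h\geq1$ are then absorbed in the errors, and the term $h=0$ does not involve $z/q$.

Suppose that $q\to0$. Then $\tau^2\nu\sim k$, $\Sigma_\ell(\lambda,q)\to1$, and $\Pi_\ell(\lambda,q)\to\ell$. Since $k\to\infty$, the two sums agree asymptotically, term by term, with those in the theorem.

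Suppose that $q$ has a positive limit. Then $\Lambda\asymp\nu^{3/2}$ and $k\asymp\nu$, so the term with the largest $h$ dominates each sum, both here and in the theorem. These terms agree because $\Sigma_0=\Pi_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
For $K\leq n^{1/3}$, this is part of Proposition \ref{prop:trees}. Otherwise, Theorem \ref{thm:main} gives $\dim H^{2k}(\Mb_{g,n})\asymp DR_g$, and Proposition \ref{prop:dominate} applies.
\end{proof}

\begin{thebibliography}{CKT}
\bibitem[ACM]{ACM} P.~Aluffi, S.~Chen, and M.~Marcolli, \emph{Log concavity of the Grothendieck class of $\Mb_{0,n}$}, preprint, 2024.
\bibitem[ADK]{ADK} B.~H.~An, G.~C.~Drummond-Cole, and B.~Knudsen, \emph{Asymptotic homology of graph braid groups}, Geom. Topol. 26 (2022).
\bibitem[AC]{AC} E.~Arbarello and M.~Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES 88 (1998).
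\bibitem[BFP]{BFP} J.~Bergstr\"om, C.~Faber, and S.~Payne, \emph{Polynomial point counts and odd cohomology vanishing on moduli spaces of stable curves}, Ann. of Math. 199 (2024).
\bibitem[CLP]{CLP} S.~Canning, H.~Larson, and S.~Payne, \emph{The eleventh cohomology group of $\Mb_{g,n}$}, Forum Math. Sigma 11 (2023).
\bibitem[CKT]{CKT} M.~Chang-Lee, S.~Kannan, and P.~Tosteson, \emph{Representation stability for moduli spaces of admissible covers}, preprint, 2025.
\bibitem[CK1]{CK0} J.~Choi and Y.-H.~Kiem, \emph{Asymptotic distribution of the Betti numbers of $\Mb_{0,n}$}, arXiv:2601.08369.
\bibitem[CK2]{CK} J.~Choi and Y.-H.~Kiem, \emph{Asymptotic distributions of the Betti and Hodge numbers of $\Mb_{g,n}$}, arXiv:2610.38161.
\bibitem[Co]{Cotti} G.~Cotti, \emph{Heavy-light wall crossings and motivic asymptotics of moduli spaces of curves. Part I}, arXiv:2611.06862.
\bibitem[De]{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971), 44 (1974).
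\bibitem[FS]{FS} P.~Flajolet and R.~Sedgewick, \emph{Analytic combinatorics}, Cambridge University Press, 2009.
\bibitem[FM]{FM} W.~Fulton and R.~MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).
\bibitem[GK]{GK} E.~Getzler and M.~Kapranov, \emph{Modular operads}, Compositio Math. 110 (1998).
\bibitem[GP]{GP} T.~Graber and R.~Pandharipande, \emph{Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. 51 (2003).
\bibitem[Ke]{Keel} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).
\bibitem[Li]{Li} L.~Li, \emph{Chow motive of Fulton--MacPherson configuration spaces and wonderful compactifications}, Michigan Math. J. 58 (2009).
\bibitem[Ma]{Manin} Yu.~I.~Manin, \emph{Generating functions in algebraic geometry and sums over trees}, The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995.
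\bibitem[PT]{PT} D.~Petersen and O.~Tommasi, \emph{The Gorenstein conjecture fails for the tautological ring of $\Mb_{2,n}$}, Invent. Math. 196 (2014).
\bibitem[Sa]{Saito} M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[Sp]{Spencer} J.~Spencer, \emph{Enumerating graphs and Brownian motion}, Comm. Pure Appl. Math. 50 (1997).
\bibitem[To]{Tosteson} P.~Tosteson, \emph{Stability in the homology of Deligne--Mumford compactifications}, Compositio Math. 157 (2021).
\bibitem[Wr]{Wright} E.~M.~Wright, \emph{The number of connected sparsely edged graphs}, J. Graph Theory 1 (1977).
\end{thebibliography}
\end{document}
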